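\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lt}{\operatorname{lt}}
\newcommand{\tp}{\mathsf T}

\begin{document}
\title[Schr\"odinger cocycles over hyperbolic toral maps]{Schr\"odinger cocycles over hyperbolic toral maps: uniform positivity, rigidity, and exceptional couplings}
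\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the Lyapunov exponent vanishes for Schr\"odinger operators obtained by sampling a nonconstant real trigonometric polynomial along a hyperbolic endomorphism of a torus. For expanding maps, including the doubling map, the exponent is bounded away from zero on the whole energy axis at every nonzero coupling. For general hyperbolic maps, in any dimension, the same holds with at most one exceptional value of the modulus of the coupling, namely Herman's threshold. The exponent vanishes exactly when the eigenvalue equation has a solution which is itself generated by a trigonometric polynomial.

For the cosine potential on the two-dimensional torus we list all zeros. There are none for the cat map or any other hyperbolic element of $\SL(2,\Z)$. The Fibonacci and Pell automorphisms each have one at the critical coupling. The results fail for entire potentials.
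\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\textit{Statement on the use of artificial intelligence.}
This manuscript, including its proofs, was written by an AI model.

\section{Introduction}\label{sec:intro}

Let $T$ be a $d\times d$ integer matrix with $\det T\ne0$, acting on $\T^d=\R^d/2\pi\Z^d$. Throughout, $T$ is \emph{hyperbolic}: no eigenvalue has modulus one. It is \emph{expanding} if all eigenvalues have modulus greater than one. Normalised Lebesgue measure $m$ is invariant and ergodic. We study the operators
\begin{equation}\label{eq:operator}
 (H_xu)_n=u_{n+1}+u_{n-1}+\lambda V(T^nx)u_n,\qquad x\in\T^d,
\end{equation}
on the line if $T$ is invertible on $\T^d$, and on the half-line otherwise. Here $\lambda\in\R\setminus\{0\}$, and
\begin{equation}\label{eq:potential}
 V(x)=\sum_{k\in\Z^d}a_ke^{ik\cdot x},\qquad a_{-k}=\overline{a_k},
\end{equation}
is a nonconstant trigonometric polynomial.

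For an energy $E\in\R$, put $W=E-\lambda V$ and
\begin{equation}\label{eq:cocycle}
 A(x)=\begin{pmatrix}W(x)&-1\\1&0\end{pmatrix},\qquad
 A_n(x)=A(T^{n-1}x)\cdots A(x).
\end{equation}
The Lyapunov exponent is
\[
 L(\lambda,E)=\lim_{n\to\infty}\frac1n\int\log\|A_n(x)\|\,dm(x).
\]

The potentials in \eqref{eq:operator} are strongly mixing. They have long been expected to resemble independent ones, for which the exponent is positive at every energy and every nonzero coupling; see \cite[Section~2]{Kr} and the introduction of \cite{Zh}. The model cases are $\lambda\cos(2^nx)$ and its analogue for the cat map. Avila, Damanik and Zhang \cite[Section~1.1]{ADZ} ask, for hyperbolic dynamics in general, when the set of zeros of the exponent is empty. We answer this question for the potentials \eqref{eq:potential}.

\subsection{Positivity at all energies}

\begin{theorem}\label{thm:expanding}
Let $T$ be expanding and let $V$ be as in \eqref{eq:potential}. Then
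\begin{equation}\label{eq:uniform}
 \inf_{E\in\R}L(\lambda,E)>0
\end{equation}
for every $\lambda\ne0$. More generally, this holds for hyperbolic $T$ whenever $V(\cdot+\kappa)\not\equiv V$ for some $\kappa\in\T^d$ which a power of $T$ sends to $0$.
\end{theorem}

For a general hyperbolic map, one coupling has to be set aside. Write $\R^d=\cU\oplus\cS$ for the splitting into the unstable and stable subspaces of $T$. Call $\xi\in\cU$ \emph{generic} if $k\cdot\xi\ne0$ for all $k\in\Q^d\setminus\{0\}$. Such vectors exist. Indeed, if an integer vector $k\neq0$ annihilated $\cU$, then the nonzero integer vectors $(T^\tp)^nk$ would tend to zero. So only countably many proper subspaces of $\cU$ are excluded.

Fix a generic $\xi$. Let $c_n$ be the nonzero coefficient $a_k$ for which $k\cdot T^n\xi$ is largest, and define
\begin{equation}\label{eq:threshold}
 \lambda_*^{-1}=\limsup_{n\to\infty}|c_0c_1\cdots c_{n-1}|^{1/n}.
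\end{equation}
If $\dim\cU=1$, then $\lambda_*=1/|c_0|$. For $V(x)=\cos(k\cdot x)$ we have $\lambda_*=2$. This is the threshold in Herman's subharmonicity argument \cite{He}, which gives $L(\lambda,E)\ge\log(|\lambda|/\lambda_*)$ and says nothing when $|\lambda|\le\lambda_*$.

\begin{theorem}\label{thm:hyperbolic}
Let $T$ be hyperbolic and let $V$ be as in \eqref{eq:potential}. Then \eqref{eq:uniform} holds for every $\lambda\notin\{0,\lambda_*,-\lambda_*\}$.
\end{theorem}

Earlier results restrict the coupling, the energy, the map or the potential. Small couplings are treated perturbatively by Chulaevsky--Spencer \cite{CS}, Bourgain--Schlag \cite{BS} and Sadel--Schulz-Baldes \cite{SS}. Large couplings are treated in \cite{He}, and for potentials with a monotonicity property by Zhang \cite{Zh} and Chiem \cite{Ch1,Ch2}. Bourgain--Bourgain-Chang \cite{BB} and Bjerkl\"ov \cite{Bj} require the expansion of $T$ to be large in terms of the potential. For the doubling map, Damanik--Killip \cite{DK} prove positivity at almost every energy.

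The closest work is \cite{ADZ}. For every nonconstant H\"older potential, it shows that the zeros of $L$ form a discrete set, which is finite under a bunching condition. It also shows that this set is empty for a residual class of potentials. These results do not decide whether a given potential has a zero. As far as we know, \eqref{eq:uniform} was open for $\lambda\cos(2^nx)$ at, for instance, $\lambda=1$ and $\lambda=2$.

Our argument for uniformity in $E$ uses compactness and gives no explicit lower bound.

\subsection{Rigidity of a zero exponent}

Theorems~\ref{thm:expanding} and~\ref{thm:hyperbolic} come from an exact description of the zeros.

\begin{theorem}\label{thm:rigidity}
Let $T$ be hyperbolic, let $V$ be as in \eqref{eq:potential}, and let $\lambda\ne0$. The following conditions on $E\in\R$ are equivalent.
\begin{enumerate}
\item $L(\lambda,E)=0$.
\item There are $\epsilon\in\{-1,1\}$ and a real trigonometric polynomial $p\not\equiv0$ on $\R^d$, with frequencies in $\Q^d$, such that
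\begin{equation}\label{eq:rigidity}
 p(Tx)+p(T^{-1}x)=\epsilon\,(E-\lambda V(x))\,p(x),\qquad x\in\R^d.
\end{equation}
\end{enumerate}
They imply $|\lambda|=\lambda_*$. If they fail for every $E$, then \eqref{eq:uniform} holds.
\end{theorem}

Condition (2) says that $\epsilon^np(T^nx)$ solves the eigenvalue equation.

The proof follows a strategy of Shamis \cite{Sh}, who shows that the $k$-step transfer matrices, $k\ge2$, of a quasiperiodic trigonometric potential have no deterministic images. That is, they cannot all carry one fixed measure on the projective line to another. In \cite{Sh}, a deterministic image is first reduced to a relation between points of the projective line or the upper half-plane. This relation is continued to complex phases, where the leading term of the potential contradicts it. We also borrow from \cite{Sh} the comparison of Wasserstein separation with the loss of a functional under Markov averaging, and the observation that two Schr\"odinger matrices differ by a translation.

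In \cite{Sh} the measures do not depend on the phase, so the continuation is automatic. A zero exponent only produces measures that depend measurably on the phase. Our main task is to prove that the corresponding points are nevertheless \emph{rational} functions of $e^{ix_1},\dots,e^{ix_d}$. Their behaviour at infinity can then be computed.

The first step is a form of the invariance principle of Ledrappier \cite{Le}, Viana \cite{Vi} and Avila--Viana \cite{AV}, which also underlies \cite{ADZ}. We prove the version we need. The passage from measurable to regular invariant objects is in the spirit of Liv\v sic theory; compare \cite{Bu}. No bunching condition is assumed.

\subsection{The cosine potential on the two-dimensional torus}

\begin{theorem}\label{thm:cosine}
Let $T\in\GL(2,\Z)$ be hyperbolic, let $V(x)=\cos(k\cdot x)$ with $k\in\Z^2\setminus\{0\}$, and let $\lambda\ne0$. Then $L(\lambda,E)=0$ if and only if $\det T=-1$, $|\lambda|=2$, and
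\[
 |\tr T|=1,\ \ E=-\lambda/2,\qquad\text{or}\qquad |\tr T|=2,\ \ E=0.
\]
In particular, \eqref{eq:uniform} holds at every $\lambda\ne0$ for every hyperbolic $T\in\SL(2,\Z)$.
\end{theorem}

Thus the expected positivity is true for the cat map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. It is false for its square root, the Fibonacci automorphism $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, and for the Pell automorphism $\left(\begin{smallmatrix}2&1\\1&0\end{smallmatrix}\right)$.

\subsection{Counterexamples to positivity}

Theorem~\ref{thm:expanding} does not extend to analytic potentials, and the exceptional coupling in Theorem~\ref{thm:hyperbolic} is needed even in $\SL(2,\Z)$.

\begin{proposition}\label{prop:examples}
We have $L(1,0)=0$ in each of the following cases.
\begin{enumerate}
\item $Tx=2x$ on $\T$, and $V$ is the nonconstant entire function
\[
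 V(x)=-e^{\cos4x-\cos2x}-e^{\cos x-\cos2x}.
\]
\item $T\in\SL(2,\Z)$ is any hyperbolic matrix with even trace, and $V$ is a suitable nonconstant real trigonometric polynomial.
\end{enumerate}
\end{proposition}

Section~\ref{sec:prelim} introduces invariant pairs of directions. Section~\ref{sec:invariance} shows that a zero exponent makes them meromorphic along stable and unstable lines, and Section~\ref{sec:rational} deduces that they are rational. Their leading terms are computed in Section~\ref{sec:degrees}. Theorems~\ref{thm:expanding}--\ref{thm:rigidity} are proved in Section~\ref{sec:positivity}, and Theorem~\ref{thm:cosine} and Proposition~\ref{prop:examples} in Section~\ref{sec:cosine}. The appendix contains a lemma on separately meromorphic functions.

\section{Dynamical and projective preliminaries}\label{sec:prelim}

\subsection{The natural extension}

Let
\[
 X=\{(x_j)_{j\le0}:x_j\in\T^d,\ Tx_{j-1}=x_j\}.
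\]
This is a compact abelian group, on which $T$ acts coordinatewise as an ergodic automorphism. We denote its Haar probability by $m$ as well. Put $\pi(x)=x_0$ and $K=\ker\pi$. Then $TK\subset K$, and $T^n\to0$ uniformly on $K$. If $|\det T|=1$, then $X=\T^d$ and $K=\{0\}$.

A vector $t\in\R^d$ acts on $X$ by $x+t=(x_j+T^jt)_{j\le0}$, so that $T(x+t)=Tx+Tt$. We write $A(x+t)=A(\pi x+t)$, which also makes sense for $t\in\C^d$. Put $A_0=I$ and $A_{-n}(x)=A_n(T^{-n}x)^{-1}$.

We treat the two directions of time together, by letting
\begin{equation}\label{eq:two-cases}
 (S,B_n,\Gamma)=(T^{-1},A_{-n},\cU)\qquad\text{or}\qquad(T,A_n,\cS\times K).
\end{equation}
In either case $B_n$ is a cocycle over $S$ with exponent $L$. The group $\Gamma$ acts on $X$ by translations and is contracted by $S$. In the second case, $B_n(x+\kappa)=B_n(x)$ for $\kappa\in K$ and $n\ge0$.

\subsection{Invariant pairs}

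Let $\cQ\cong\C\mathbb P^2$ be the projective space of symmetric $2\times2$ complex matrices. We identify an unordered pair $\{[v],[\tilde v]\}$ of points of $\C\mathbb P^1$, possibly equal, with $[v\tilde v^\tp+\tilde vv^\tp]\in\cQ$. A matrix $M\in\SL(2,\C)$ acts by $[G]\mapsto[MGM^\tp]$. We use the Fubini--Study metric, normalised to have diameter one. The Lipschitz constant of $M$ on $\cQ$ is at most $\|M\|^4$.

\begin{definition}
An \emph{invariant pair} is a Borel map $q:X\to\cQ$ with $q(Tx)=A(x)q(x)$ almost everywhere. It is \emph{meromorphic along} $e\in\R^d$ if, for almost every $x$, the map $t\mapsto q(x+te)$ agrees almost everywhere on $\R$ with a holomorphic map $\C\to\cQ$. It is \emph{regular} if it is meromorphic along every $e\in\cU\cup\cS$ and agrees almost everywhere with a function of $\pi x$.
\end{definition}

The next lemma is classical; see, for example, \cite{Th}. It is the phase-dependent counterpart of the reduction used in \cite{Sh}.

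\begin{lemma}\label{lem:existence}
An invariant pair exists.
\end{lemma}

\begin{proof}
The projective cocycle on $X\times\R\mathbb P^1$ has an invariant probability projecting to $m$. Its conditional measures satisfy $A(x)_*m_x=m_{Tx}$ almost everywhere. If $m_x$ has atoms of mass at least $1/2$, there are one or two of them, and they define $q(x)$. Otherwise $m_x$ has a conformal barycentre $z(x)$ in the upper half-plane \cite{DE}, and we put $q(x)=\{z(x),\overline{z(x)}\}$. Both constructions are Borel and $\SL(2,\R)$-equivariant.
\end{proof}

\section{Deterministic images and holonomy invariance}\label{sec:invariance}

\begin{proposition}\label{prop:invariance}
If $L(\lambda,E)=0$, then every invariant pair is regular.
\end{proposition}

Throughout this section $L=0$, and $(S,B_n,\Gamma)$ is either triple in \eqref{eq:two-cases}.

\subsection{Holonomies}

Let $X_0$ be the set of $x$ with $\|B_n(x)\|=e^{o(n)}$ as $n\to+\infty$. It is $S$-invariant and has full measure. For $x\in X_0$ put $H^n_x(t)=B_n(x+t)^{-1}B_n(x)$, where $t\in\Gamma$ and its vector component may be complex. There is $\theta<1$ such that
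\[
 B_1(S^nx+S^nt)^{-1}B_1(S^nx)=I+O(\theta^n)
\]
locally uniformly in $t$. Consequently,
\[
 H_x^{n+1}(t)=H_x^n(t)\bigl(I+O(\theta^n\|B_n(x)\|^2)\bigr).
\]
Hence $H_x(t)=\lim_nH^n_x(t)\in\SL(2,\C)$ exists. It is entire in the vector component of $t$ and independent of the $K$-component. Since $B_n(x+t)=B_n(x)H_x^n(t)^{-1}$, the set $X_0$ is $\Gamma$-invariant. The definition gives, for $t,t'\in\Gamma$ and $n\ge0$,
\begin{equation}\label{eq:holonomy}
 \begin{aligned}
 H_x(t+t')&=H_{x+t}(t')H_x(t),\\
 H_x(t)&=B_n(x+t)^{-1}H_{S^nx}(S^nt)B_n(x).
 \end{aligned}
\end{equation}

\subsection{The loss of entropy under averaging}

\begin{proof}[Proof of Proposition~\ref{prop:invariance}]
Let $q$ be an invariant pair and put $g_x(t)=H_x(t)^{-1}q(x+t)$. We show that, for almost every $x$, the function $g_x$ is almost everywhere constant on $\Gamma$.

\smallskip\noindent\emph{An auxiliary Markov chain.}
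Let $x_0$ have law $m$. Let $\gamma_0,\gamma_1,\dots\in\Gamma$ be independent of each other and of $x_0$, with a standard Gaussian vector component and an independent Haar distributed $K$-component. Put
\[
 t_n=\sum_{j<n}S^j\gamma_j,\qquad t_\infty=\lim_{n\to\infty}t_n,\qquad
 x_{j+1}=S^{-1}(x_j+\gamma_j).
\]
The limit exists almost surely, and its law is equivalent to Haar measure on $\Gamma$. Each $x_j$ has law $m$ and is independent of $\gamma_j,\gamma_{j+1},\dots$. Also, $S^nx_n=x_0+t_n$. Define
\[
 M_j=H_{x_j}(\gamma_j)^{-1}B_1(x_{j+1}),\qquad\Pi_n=M_0\cdots M_{n-1}.
\]
Induction using \eqref{eq:holonomy} gives $\Pi_n=H_{x_0}(t_n)^{-1}B_n(x_n)$. The first factor converges almost surely, and $x_n$ has law $m$. So $n^{-1}\log\|\Pi_n\|\to0$ in probability, and therefore
\begin{equation}\label{eq:subexp}
 \max_{j\le n}\mathbf P\{\|\Pi_j\|>e^{\varepsilon n}\}\longrightarrow0
 \qquad\text{for every }\varepsilon>0.
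\end{equation}

Let $\nu_x$ be the law of $g_x(t_\infty)$ for fixed $x$, and put $Z=g_{x_0}(t_\infty)$. By \eqref{eq:holonomy} and the invariance of $q$,
\[
 Z=\Pi_n\,g_{x_n}\Bigl(\sum_{j\ge0}S^j\gamma_{n+j}\Bigr)\qquad\text{almost surely}.
\]
Thus the conditional law of $Z$ given $x_0,\gamma_0,\dots,\gamma_{n-1}$ is $\eta_n=(\Pi_n)_*\nu_{x_n}$.

\smallskip\noindent\emph{Wasserstein separation is impossible.}
Let $d_{\rm W}$ be the $1$-Wasserstein distance on $\cQ$. The number
\[
 \delta=\mathbf E\,d_{\rm W}\bigl((M_j)_*\nu_{x_{j+1}},\nu_{x_j}\bigr)
\]
does not depend on $j$. Suppose that $\delta>0$, and fix $0<\varepsilon<\delta^2/40$. Since $\cQ$ has real dimension four, it has a Borel partition $\mathcal P$ into at most $Ce^{20\varepsilon n}$ sets of diameter at most $e^{-5\varepsilon n}$. Put
\[
 \Delta_j=\frac12\sum_{P\in\mathcal P}|\eta_{j+1}(P)-\eta_j(P)|.
\]
The map $\Pi_j^{-1}$ carries $\eta_{j+1}$ and $\eta_j$ to $(M_j)_*\nu_{x_{j+1}}$ and $\nu_{x_j}$. If $\|\Pi_j\|\le e^{\varepsilon n}$, it carries the cells of $\mathcal P$ to sets of diameter at most $e^{-\varepsilon n}$. Coupling within these sets, we obtain on this event
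\[
 d_{\rm W}\bigl((M_j)_*\nu_{x_{j+1}},\nu_{x_j}\bigr)\le e^{-\varepsilon n}+\Delta_j.
\]
By \eqref{eq:subexp}, $\mathbf E\Delta_j\ge\delta/2$ for all $j<n$ once $n$ is large.

Let $\mathsf h_j=-\mathbf E\sum_P\eta_j(P)\log\eta_j(P)$. Each sequence $\eta_j(P)$ is a martingale, so Pinsker's inequality gives
\[
 \mathsf h_j-\mathsf h_{j+1}
 =\mathbf E\sum_P\eta_{j+1}(P)\log\frac{\eta_{j+1}(P)}{\eta_j(P)}
 \ge2\,\mathbf E\Delta_j^2\ge\frac{\delta^2}2.
\]
Summing over $j<n$ yields $n\delta^2/2\le\mathsf h_0\le20\varepsilon n+\log C$, which is false for large $n$. Hence $\delta=0$.

\smallskip\noindent\emph{Conclusion.}
We now have the deterministic-image relation $(M_j)_*\nu_{x_{j+1}}=\nu_{x_j}$, so $\eta_n=\eta_0$ for all $n$. By martingale convergence, $\eta_n$ tends weakly to the point mass at $Z$. Thus $\nu_x$ is almost surely a point mass, at $\tilde q(x)$ say, and
\[
 q(x+t)=H_x(t)\tilde q(x)\qquad\text{for almost every }(x,t)\in X\times\Gamma.
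\]
The right side is holomorphic in the vector component of $t$ and independent of the $K$-component. By Fubini's theorem, the first case of \eqref{eq:two-cases} shows that $q$ is meromorphic along each $e\in\cU$. The second shows that $q$ is meromorphic along each $e\in\cS$ and is a function of $\pi x$.
\end{proof}

\section{Rationality of regular pairs}\label{sec:rational}

We regard a regular pair as a periodic function on $\R^d$. The following lemma is of the type studied in \cite{Shi,JP2}. We deduce it from Rothstein's theorem in the appendix.

\begin{lemma}\label{lem:separate}
Let $f:\R^d\to\C$ be measurable. Suppose that, on almost every line parallel to each coordinate axis, $f$ agrees almost everywhere with a function meromorphic on $\C$. Then $f$ agrees almost everywhere with a function meromorphic on $\C^d$.
\end{lemma}

\begin{proposition}\label{prop:rational}
A regular invariant pair agrees almost everywhere with $[G(x)]$, where the entries of the symmetric matrix $G$ are trigonometric polynomials on $\T^d$.
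\end{proposition}

\begin{proof}
Choose an affine chart of $\cQ$ that contains $q(x)$ for almost every $x$; a random chart has this property. Apply Lemma~\ref{lem:separate} to the two coordinates of $q$, in a basis of $\R^d$ consisting of vectors from $\cU\cup\cS$. Then $q$ extends meromorphically to $\C^d$. We may write $q=[G]$, where $G$ is entire and the common zero set of its entries has codimension at least two. Such a representation is unique up to a zero-free entire factor.

From now on we use the standard coordinates $z=x+iy$. The function $\phi=\log\|G\|$ is plurisubharmonic. Periodicity and invariance of $q$ extend to $\C^d$ by the identity theorem. Hence $\phi(z+2\pi n)-\phi(z)$ is pluriharmonic for $n\in\Z^d$, and
\begin{equation}\label{eq:phi}
 \phi(Tz)-\phi(z)-\beta(z)\ \text{ is pluriharmonic},\qquad
 \beta=\log\frac{\|AGA^\tp\|}{\|G\|}.
\end{equation}
The function $\beta$ is periodic in $x$. Since $V$ is a trigonometric polynomial,
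\begin{equation}\label{eq:beta}
 |\beta(z)|\le2\log\|A(z)\|\le C(1+|y|).
\end{equation}

The distributions $\Omega_{jk}=4\partial_{z_j}\partial_{\bar z_k}\phi$ are periodic in $x$. Let $\Omega^{\rm av}_{jk}(y)$ be their averages over $x\in\T^d$. Averaging the identity $\partial_{z_l}\Omega_{jk}=\partial_{z_j}\Omega_{lk}$ gives $\partial_{y_l}\Omega^{\rm av}_{jk}=\partial_{y_j}\Omega^{\rm av}_{lk}$. The matrix $\operatorname{Re}\Omega^{\rm av}$ is symmetric and nonnegative. By the Poincar\'e lemma, applied twice, it is the Hessian of a convex function $\Theta$ on $\R^d$.

As $T$ preserves $m$, \eqref{eq:phi} shows that $\Theta(Ty)-\Theta(y)-\int\beta(x+iy)\,dm(x)$ has zero Hessian. So it is affine, and \eqref{eq:beta} gives
\[
 |\Theta(Ty)-\Theta(y)|\le C(1+|y|).
\]
For $y\in\cU$ we sum this estimate along the backward orbit until it enters the unit ball. This takes $O(\log(2+|y|))$ steps, and the norms along the orbit have sum $O(|y|)$. Thus $\Theta(y)\le C'(1+|y|)$ on $\cU$. The forward orbit gives the same bound on $\cS$, and convexity then gives such a bound on $\R^d$. Therefore $\Theta$ is globally Lipschitz.

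It follows that $\Omega^{\rm av}_{jj}=\partial_{y_j}^2\Theta$ has finite mass on each set where the coordinates other than $y_j$ are bounded. By Fubini's theorem, for almost every value of the other complex variables, the curve $z_j\mapsto q(z)$ has finite Fubini--Study area on $\C/2\pi\Z$. A holomorphic curve of finite area extends over both ends of this cylinder, so it is rational in $\zeta_j=e^{iz_j}$.

Let $f$ be an affine coordinate of $q$. For some $D$, its degree in $\zeta_j$ is at most $D$ on a set of values of the other variables of positive measure. The Wronskian in $\zeta_j$ of the functions $\zeta_j^a$ and $\zeta_j^af$, $0\le a\le D$, is meromorphic and vanishes for these values. Hence it vanishes identically. On a polydisc where $f$ is holomorphic, it is therefore rational in each $\zeta_j$ for all values of the other variables. A holomorphic function that is rational in each variable separately is rational \cite[Chapter~IX]{BM}. Clearing denominators finishes the proof.
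\end{proof}

\section{Polynomial solutions and their leading terms}\label{sec:degrees}

Let $\cR$ be the ring of complex trigonometric polynomials on $\R^d$ with frequencies in $\Q^d$. It is an integral domain whose units are the monomials $ce^{i\ell\cdot x}$, $c\ne0$. The map $\sigma f=f\circ T$ is an automorphism of $\cR$. Put $W_n=\sigma^nW$ for $n\in\Z$, and regard $A_n$ as a matrix over $\cR$.

\begin{definition}
A \emph{polynomial solution} is a sequence $(u_n)_{n\in\Z}$ in $\cR$, not identically zero, such that for some $r\ge1$ and $\mu\in\C\setminus\{0\}$,
\begin{equation}\label{eq:solution}
 u_{n+1}+u_{n-1}=W_nu_n,\qquad u_{n+r}=\mu\,\sigma^ru_n,\qquad n\in\Z.
\end{equation}
\end{definition}

\subsection{From pairs to solutions}

The next reduction is modelled on the treatment of Riccati equations in difference Galois theory \cite{PS}.

\begin{lemma}\label{lem:roots}
Every regular invariant pair has the form $\{[u_0:u_{-1}],[\tilde u_0:\tilde u_{-1}]\}$ for polynomial solutions $u$ and $\tilde u$.
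\end{lemma}

\begin{proof}
Call a vector or matrix over $\cR$ \emph{reduced} if the common zero set of its entries in $\C^d$ has codimension at least two. Any finitely many elements of $\cR$ lie in a ring of Laurent polynomials, where this means that the entries are coprime. Hence every nonzero vector is a multiple of a reduced one, and proportional reduced vectors differ by a monomial factor. Being reduced is preserved by $\sigma$ and by multiplication by elements of $\SL(2,\cR)$.

By Proposition~\ref{prop:rational}, $q=[G]$ with $G$ reduced. Then $\sigma G=\chi AGA^\tp$ for a monomial $\chi$, so $\sigma(\det G)=\chi^2\det G$. Suppose that $\det G\ne0$. The set of differences of its frequencies is finite and invariant under $T^\tp$. No eigenvalue of $T$ is a root of unity, so this set is $\{0\}$. Thus $\det G$ is zero or a monomial, and $-\det G$ is a square in $\cR$. The quadratic form $G$ therefore factors, and $q=\{[v],[\tilde v]\}$ with reduced $v,\tilde v\in\cR^2$.

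The matrix $A$ maps $[v],[\tilde v]$ to $[\sigma v],[\sigma\tilde v]$, in one order or the other. In both cases $A_2v$ is proportional to $\sigma^2v$, so $A_2v=\mu e^{i\ell\cdot x}\sigma^2v$. Multiply $v$ by $e^{i\ell'\cdot x}$, where $((T^\tp)^2-I)\ell'=\ell$. We may then assume that $A_2v=\mu\sigma^2v$. Define $u$ by $(u_n,u_{n-1})^\tp=A_nv$. Since $A_{n+2}=\sigma^2(A_n)A_2$, it satisfies \eqref{eq:solution} with $r=2$. The same applies to $\tilde v$.
\end{proof}

\subsection{Behaviour at infinity}

Let $\xi\in\cU$ be generic. For $f\in\cR\setminus\{0\}$, let $\deg f$ be the maximum of $\ell\cdot\xi$ over the frequencies $\ell$ of $f$, and put $\deg0=-\infty$. The maximum is attained at a single frequency, and we denote the corresponding term by $\lt f$. This term dominates $f(x-is\xi)$ as $s\to+\infty$. We have $\lt(fg)=\lt f\,\lt g$, and we put $\deg(f/g)=\deg f-\deg g$.

The frequencies of $V$ form a symmetric set different from $\{0\}$. Hence
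\[
 w_n:=\deg W_n=\max_{a_k\ne0}k\cdot T^n\xi>0,
\]
and $w_n$ does not change when $\xi$ is replaced by $-\xi$. It decays exponentially as $n\to-\infty$. The coefficient of $\lt W_n$ is $-\lambda c_n$.

\begin{lemma}\label{lem:degree}
For every polynomial solution and every $n\in\Z$, we have $u_n\ne0$ and
\begin{equation}\label{eq:degree}
 \lt u_{n+1}=\lt W_n\,\lt u_n,\qquad\deg u_n=\sum_{j<n}w_j.
\end{equation}
\end{lemma}

\begin{proof}
Put $h_n=\deg u_n$. Since $w_n>0$, the recurrence gives two implications whenever $u_n\ne0$:
\begin{align}
 h_{n-1}\le h_n&\ \Longrightarrow\ \lt u_{n+1}=\lt W_n\,\lt u_n,\quad h_{n+1}=h_n+w_n,\label{eq:forward}\\
 h_{n+1}\le h_n&\ \Longrightarrow\ h_{n-1}=h_n+w_n.\label{eq:backward}
\end{align}
If $u_n=0$, then $u_{n+1}\ne0$, and \eqref{eq:forward} shows inductively that all later terms are nonzero. This contradicts $u_{n+r}=\mu\sigma^ru_n$. So no term vanishes.

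Since $u_{n-jr}=\mu^{-j}\sigma^{-jr}u_n$ and $T^{-jr}\xi\to0$, we have $h_n\to0$ as $n\to-\infty$. If $h_n$ is strictly increasing, \eqref{eq:forward} gives \eqref{eq:degree}. Otherwise $h_{n_0+1}\le h_{n_0}$ for some $n_0$, and iterating \eqref{eq:backward} gives
\begin{equation}\label{eq:bad}
 h_n=-\sum_{j\le n}w_j,\qquad n\le n_0.
\end{equation}

The same alternative holds for the degrees $h_n'$ defined by $-\xi$. In both of its cases, $h_n'\le\sum_{j<n}w_j$ for all sufficiently negative $n$. So \eqref{eq:bad} would give $h_n+h_n'\le-w_n<0$. But $h_n+h_n'$ is the difference between the largest and smallest values of $\ell\cdot\xi$ on the frequencies of $u_n$, which is nonnegative. This excludes \eqref{eq:bad}.
\end{proof}

\begin{lemma}\label{lem:unique}
Any two polynomial solutions are proportional over $\C$. If one exists, it is a multiple of $u_n=\mu^n\sigma^np$, with $p$ real-valued and $\mu\in\R\setminus\{0\}$. Moreover,
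\begin{equation}\label{eq:multiplier}
 |\mu|=|\lambda|/\lambda_*,\qquad L(\lambda,E)=\bigl|\log|\mu|\bigr|.
\end{equation}
\end{lemma}

\begin{proof}
Let $u,\tilde u$ be polynomial solutions. We may use the same $r$ for both, with multipliers $\mu,\tilde\mu$. By \eqref{eq:degree}, $\lt u_n=c\,\lt\tilde u_n$ for a constant $c\ne0$ independent of $n$. The leading coefficient of $u_{jr}$ is $\mu^j$ times one of the finitely many nonzero coefficients of $u_0$, and similarly for $\tilde u$. So $(\mu/\tilde\mu)^j$ takes finitely many values, and $\mu/\tilde\mu$ is a root of unity. Replacing $r$ by a multiple, we may assume that $\mu=\tilde\mu$. Then $u-c\tilde u$ satisfies \eqref{eq:solution}, and its degrees are smaller than those in \eqref{eq:degree}. It must be zero.

The sequences $\overline{u_n}$ and $\sigma^{-1}u_{n+1}$ are also polynomial solutions, and hence multiples of $u$. So we may take $u$ real, and then $u_n=\mu^n\sigma^np$ with $p=u_0$ and $\mu$ real. By \eqref{eq:degree}, the leading coefficient of $u_n$ has modulus $|\lambda|^n|c_0\cdots c_{n-1}|$ times a positive constant. It is also $|\mu|^n$ times one of finitely many positive numbers. This proves the first identity in \eqref{eq:multiplier}.

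Finally, $v=(u_0,u_{-1})^\tp$ satisfies $A_n(x)v(x)=\mu^nv(T^nx)$. It is nonzero almost everywhere, and it is defined on a torus $\R^d/2\pi N\Z^d$, on which $T$ preserves Lebesgue measure. Thus $n^{-1}\log\|A_nv\|\to\log|\mu|$ in measure. By Oseledets' theorem, this sequence converges at almost every point to $L$ or $-L$.
\end{proof}

Lemmas~\ref{lem:roots} and~\ref{lem:unique} give the conclusion we shall use.

\begin{proposition}\label{prop:double}
If a regular invariant pair exists, then there is a polynomial solution $u$, and both points of the pair equal $[u_0:u_{-1}]$ almost everywhere.
\end{proposition}

\section{Positivity and uniformity in the energy}\label{sec:positivity}

\subsection{Limits of small exponents}

To obtain \eqref{eq:uniform} from pointwise positivity, we need the following statement. Its proof begins with the compactness argument of Furstenberg--Kifer \cite{FK}.

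\begin{proposition}\label{prop:limit}
If $E_j\to E$ and $L(\lambda,E_j)\to0$, then $L(\lambda,E)=0$.
\end{proposition}

\begin{proof}
Suppose that $L=L(\lambda,E)>0$, and let $o_\pm:X\to\R\mathbb P^1$ be the Oseledets directions at the energy $E$. We show that the invariant pair $q=\{o_+,o_-\}$ is regular. Since $o_+\ne o_-$, this contradicts Proposition~\ref{prop:double}.

\smallskip\noindent\emph{Approximation by graphs.}
Take either triple in \eqref{eq:two-cases}, and write $B_n^j$ for the cocycle at $E_j$. Choose $n_j\to\infty$ such that $n_j^{-1}\int\log\|B^j_{n_j}\|\,dm\to0$. Fix a unit vector $v\in\R^2$ and put
\[
 f_{j,n}(x)=[B^j_n(x)^{-1}v],\qquad
 \mathbf m_j=\frac1{n_j}\sum_{n=0}^{n_j-1}(\mathrm{Id},f_{j,n})_*m.
\]
These are the Ces\`aro averages of $m\times\delta_{[v]}$ under the inverse of the projective cocycle $(S,B_1^j)$. Any weak limit $\mathbf m$ projects to $m$ and is invariant under the projective cocycle at $E$. It is therefore a convex combination of the measures on the graphs of $o_+$ and $o_-$; see \cite[Chapter~5]{ViB}.

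The logarithm of the one-step expansion has integrals $L$ and $-L$ on these two graphs. Its integral against $\mathbf m$ is, by telescoping,
\[
 \lim_{j\to\infty}\frac1{n_j}\int\log\|B^j_{n_j}(x)^{-1}v\|\,dm(x)=0.
\]
Hence $\mathbf m_j\to\mathbf m$, where $\mathbf m$ has conditional measures $\frac12(\delta_{o_+(x)}+\delta_{o_-(x)})$.

In the second case of \eqref{eq:two-cases}, each $\mathbf m_j$ is invariant under translations by $K$. So is $\mathbf m$, and thus $q$ is a function of $\pi x$. It remains to prove that $q$ is meromorphic along $e$, where $e\in\cU$ in the first case and $e\in\cS$ in the second.

\smallskip\noindent\emph{A bound on complex lines.}
The function $P(x,w)=B_n^j(x+we)^{-1}v$ is entire and zero-free in $w$. By translation invariance of $m$, the subharmonic function $\int\log\|P(x,w)\|\,dm(x)$ depends only on $y=\operatorname{Im}w$, and so it is convex in $y$. As in \eqref{eq:beta}, it is at most $Cn+D|y|$, where $D=C\sum_{i\ge0}|S^ie|$ does not depend on $j$ or $n$. Hence it is $D$-Lipschitz. Consequently the nonnegative function
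\[
 J_R(x)=\frac1{2\pi}\int_0^{2\pi}\log\|P(x,Re^{i\theta})\|\,d\theta-\log\|P(x,0)\|
\]
satisfies $\int J_R\,dm\le DR$. Divide $P(x,\cdot)$ by a zero-free holomorphic function on $|w|<R$ whose boundary modulus is $\|P(x,\cdot)\|$. We obtain a holomorphic map $P_R$ into $\C^2$ with
\begin{equation}\label{eq:normal}
 [P_R(w)]=[P(x,w)],\qquad\|P_R\|\le1,\qquad\|P_R(0)\|=e^{-J_R(x)}.
\end{equation}

Let $\mathcal L$ be the Polish space of measurable maps $F:\R\to\C\mathbb P^1$, with local convergence in measure. For $\varepsilon>0$, let $\mathcal K_\varepsilon$ consist of those $F$ which, for every integer $R\ge1$, agree almost everywhere on $(-R,R)$ with $[P_R]$ for some holomorphic $P_R:\{|w|<R\}\to\C^2$ satisfying
\[
 \|P_R\|\le1,\qquad\|P_R(0)\|\ge\exp(-2^RDR/\varepsilon).
\]
By Montel's theorem, $\mathcal K_\varepsilon$ is compact. Its elements are restrictions of holomorphic maps $\C\to\C\mathbb P^1$.

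Let $\mathbf M_j$ be the law of $(x,F)$, where $F(t)=f_{j,n}(x+te)$, the point $x$ has law $m$, and $n$ is independent and uniform in $\{0,\dots,n_j-1\}$. By \eqref{eq:normal} and Markov's inequality, $\mathbf M_j(X\times\mathcal K_\varepsilon)\ge1-\varepsilon$. So a subsequence converges to a probability $\mathbf M$ under which $F$ is almost surely the restriction of a holomorphic map.

\smallskip\noindent\emph{Identification of the limit.}
For $\chi\in C_c(\R)$ and $\psi\in C(X\times\C\mathbb P^1)$, the functional $\int\chi(t)\psi(x+te,F(t))\,dt$ is bounded and continuous on $X\times\mathcal L$. Its mean under $\mathbf M_j$ is $\int\chi\,dt\int\psi\,d\mathbf m_j$. Passing to the limit, we find that $(x+te,F(t))$ has law $\mathbf m$ under $\mathbf M$ for almost every $t$.

Let $\mathbf M_x$ be the conditional law of $F$ given $x$. For almost every $x$ and $t$, the value $F(t)$ then equals each of $o_\pm(x+te)$ with $\mathbf M_x$-probability $1/2$. In particular, $\mathbf M_x$-almost every $F$ takes one of these two values at almost every $t$. Among any three holomorphic maps with this property, two agree on a set of positive measure and hence coincide. So $\mathbf M_x$ is carried by two holomorphic maps $F_1,F_2$, and $q(x+te)=\{F_1(t),F_2(t)\}$ for almost every $t$. Thus $q$ is meromorphic along $e$.
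\end{proof}

\subsection{Proofs of the positivity theorems}

\begin{proof}[Proof of Theorems~\ref{thm:hyperbolic} and~\ref{thm:rigidity}]
Suppose that $L(\lambda,E)=0$. Lemma~\ref{lem:existence} and Proposition~\ref{prop:invariance} give a regular invariant pair. By Proposition~\ref{prop:double} and Lemma~\ref{lem:unique}, there is a real polynomial solution $\mu^n\sigma^np$. By \eqref{eq:multiplier}, $\mu=\pm1$ and $|\lambda|=\lambda_*$. The recurrence at $n=0$ is \eqref{eq:rigidity} with $\epsilon=\mu$. Conversely, \eqref{eq:rigidity} makes $\epsilon^n\sigma^np$ a polynomial solution, and \eqref{eq:multiplier} gives $L(\lambda,E)=0$.

For large $|E|$ we have $L(\lambda,E)\ge\log(|E|-|\lambda|\|V\|_\infty-1)$. So if \eqref{eq:uniform} fails, the exponent tends to zero along a convergent sequence of energies. By Proposition~\ref{prop:limit}, it vanishes at the limit. This completes the proof of Theorem~\ref{thm:rigidity}, and Theorem~\ref{thm:hyperbolic} follows.
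\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expanding}]
By Theorem~\ref{thm:rigidity}, it is enough to exclude $L(\lambda,E)=0$. In that case Propositions~\ref{prop:invariance} and~\ref{prop:double} give a polynomial solution $u_n=\mu^n\sigma^np$ for which $z=u_{-1}/u_0$ is $2\pi\Z^d$-periodic. By \eqref{eq:solution} and \eqref{eq:degree},
\begin{equation}\label{eq:riccati}
 \frac1{z(Tx)}=W(x)-z(x),\qquad\deg z=-w_{-1}<0.
\end{equation}

We claim that $W$ and $z$ are periodic with respect to $\Lambda_j=2\pi T^{-j}\Z^d$ for every $j\ge0$. This is true for $j=0$. Assume it for $j$, and let $\kappa\in\Lambda_{j+1}$. The left side of the Riccati equation in \eqref{eq:riccati} takes the same value at $x$ and $x+\kappa$. Hence
\[
 W(x+\kappa)-W(x)=z(x+\kappa)-z(x).
\]
Real translations preserve degrees, so the right side has negative degree. The left side is a real trigonometric polynomial, whose degree is nonnegative unless it is zero. Both sides therefore vanish, which proves the claim.

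Thus $V$ is invariant under every $\kappa\in\T^d$ which a power of $T$ sends to $0$. This contradicts the general hypothesis of the theorem. If $T$ is expanding, these points are dense, so the hypothesis holds for every nonconstant $V$.
\end{proof}

\section{The cosine potential and sharpness of the hypotheses}\label{sec:cosine}

\subsection{Proof of Theorem~\ref{thm:cosine}}

Replacing $T$ by $-T$ does not change $V(T^nx)$. So we may assume that the eigenvalues of $T$ are $\rho>1$ and $\rho'=\det T/\rho$. They are conjugate quadratic irrationals.

Identify $\Q(\rho)$ with $\Q^2$ by sending $f(\rho)$ to $f(T^\tp)k$, for rational polynomials $f$. Then $k$ corresponds to $1$, and $T^\tp$ acts as multiplication by $\rho$. Normalise the unstable and stable eigenvectors of $T$ by $k\cdot e_u=k\cdot e_s=1$. A frequency $\alpha\in\Q(\rho)$ has scalar product $\alpha$ with $e_u$, and its Galois conjugate $\alpha'$ is its scalar product with $e_s$.

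\smallskip\noindent\emph{Necessity.}
Let $L(\lambda,E)=0$. Theorem~\ref{thm:rigidity} gives $|\lambda|=2$ and a real solution $p$ of \eqref{eq:rigidity}. Apply Lemma~\ref{lem:degree} with $\xi=e_u$, for which $w_n=\rho^n$. The largest frequency of $p$ is
\[
 \alpha_*=\sum_{j<0}\rho^j=\frac1{\rho-1}.
\]
Equation \eqref{eq:rigidity} is unchanged when $T$ is replaced by $T^{-1}$. Applying the lemma to $T^{-1}$ with $\xi=e_s$, we find that the largest value of $\alpha'$ on the frequencies of $p$ is also $1/(\rho-1)$. Since $p$ is real, its Fourier coefficients satisfy
\begin{equation}\label{eq:box}
 \hat p(\alpha_*)\ne0,\qquad
 \hat p(\alpha)=0\ \text{ unless }\ \max\{|\alpha|,|\alpha'|\}\le\frac1{\rho-1}.
\end{equation}
Now $|\alpha_*'|=1/(1-\rho')$, so \eqref{eq:box} gives $\rho-1\le1-\rho'$, that is, $\tr T\le2$. If $\det T=1$, then $\tr T=\rho+\rho^{-1}>2$. Hence $\det T=-1$, and $\tr T=\rho-\rho^{-1}\in\{1,2\}$.

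With $g=\lambda/2=\pm1$, equation \eqref{eq:rigidity} reads
\begin{equation}\label{eq:fourier}
 \epsilon\bigl(\hat p(\alpha/\rho)+\hat p(\alpha\rho)\bigr)
 =E\hat p(\alpha)-g\bigl(\hat p(\alpha-1)+\hat p(\alpha+1)\bigr).
\end{equation}

If $\tr T=2$, then $\rho=1+\sqrt2$ and $\alpha_*=-\alpha_*'=1/\sqrt2$. By \eqref{eq:box}, $\hat p$ vanishes at $\alpha_*\rho^{\pm1}$ and at $\alpha_*\pm1$. So \eqref{eq:fourier} at $\alpha_*$ gives $E=0$.

If $\tr T=1$, then $\rho=(1+\sqrt5)/2=\alpha_*$. By \eqref{eq:box}, $\hat p$ vanishes at $2$, $3$, $2\rho^{\pm1}$, $\rho^2$ and $\pm\rho^{-2}$. Taking $\alpha=2$ in \eqref{eq:fourier} gives $\hat p(1)=0$, and hence $\hat p(-1)=0$. Taking $\alpha=\rho$ and $\alpha=\rho^{-1}$ gives
\[
 E\hat p(\rho)=g\hat p(\rho^{-1}),\qquad E\hat p(\rho^{-1})=g\hat p(\rho).
\]
Thus $|E|=1$. Next, $\alpha=0$ gives $(2\epsilon-E)\hat p(0)=0$, so $\hat p(0)=0$. Finally, $\alpha=1$ gives $\hat p(\rho^{-1})=-\hat p(\rho)$. Therefore $E=-g$.

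\smallskip\noindent\emph{Sufficiency.}
Let $\det T=-1$ and $|\lambda|=2$, and put $\phi_n=k\cdot T^nx$. If $\tr T=1$, then $\phi_{n+1}=\phi_n+\phi_{n-1}$. Hence
\[
 (1+2\cos\phi_0)(\cos\phi_1-\cos\phi_{-1})=\cos\phi_2-\cos\phi_{-2}.
\]
This is \eqref{eq:rigidity} with $p=\cos\phi_1-\cos\phi_{-1}$ and $E=\epsilon=-\lambda/2$.

If $\tr T=2$, put $\theta_n=(\phi_n+\phi_{n-1})/2$. The recurrence $\phi_{n+1}=2\phi_n+\phi_{n-1}$ gives $\theta_1+\theta_{-1}=2\phi_0$ and $\theta_1-\theta_{-1}=2\theta_0$. Hence
\[
 \cos\theta_1+\cos\theta_{-1}=2\cos\phi_0\cos\theta_0.
\]
This is \eqref{eq:rigidity} with $p=\cos\theta_0$, $E=0$ and $\epsilon=-\lambda/2$. Theorem~\ref{thm:rigidity} gives $L=0$ in both cases. It also gives the last assertion of Theorem~\ref{thm:cosine}. \qed

\subsection{Proof of Proposition~\ref{prop:examples}}

In case (1), $V(0)\ne V(\pi)$. The sequence $u_n=\exp\cos(2^{n+1}x)$, $n\ge-1$, solves the eigenvalue equation with $\lambda=1$ and $E=0$. It is bounded above and away from zero, so $L(1,0)=0$ by Oseledets' theorem.

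In case (2), write $\tr T=2b$, so that $T+T^{-1}=2bI$. Take $k\in\Z^2\setminus\{0\}$ and put $\ell=T^\tp k-bk$, a nonzero integer vector. For $p(x)=\sin(k\cdot x)$,
\[
 p(Tx)+p(T^{-1}x)=2\sin(bk\cdot x)\cos(\ell\cdot x).
\]
Thus \eqref{eq:rigidity} holds with $\lambda=\epsilon=1$, $E=0$ and
\[
 V(x)=-2\cos(\ell\cdot x)\,\frac{\sin(bk\cdot x)}{\sin(k\cdot x)},
\]
which is a nonconstant real trigonometric polynomial. \qed

\appendix
\section{Proof of Lemma~\ref{lem:separate}}

We use three results from the literature.
\begin{enumerate}
\item[(R)] \emph{Rothstein's theorem.} Let $F$ be holomorphic on a product $D\times D'$ of polydiscs, with $D'\subset\C^s$. If $F(a,\cdot)$ extends meromorphically to $\C^s$ for all $a$ in a non-pluripolar subset of $D$, then $F$ extends meromorphically to $D\times\C^s$. See \cite[Theorem~4.1 and step~(4) of its proof]{JP2}. The function $-\log(\rho_F)_*$ defined there by the radius of meromorphy is plurisubharmonic. It equals $-\infty$ on a non-pluripolar set, and hence everywhere.
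\item[(E)] A meromorphic function on a domain in $\C^d$ extends meromorphically to the envelope of holomorphy of that domain \cite[Theorem~3.6.6]{JP1}.
\item[(P)] If $Y\subset[-1,1]^d$ occupies at least a quarter of the cube and $P$ is a polynomial of degree at most $2N$, then $|P|\le C_d^{N+1}\|P\|_{L^2(Y)}$ on the unit polydisc. This follows from the Remez inequality in several variables \cite{BG} and Bernstein's bound for the growth of a polynomial off an interval.
\end{enumerate}
Recall also that a subset of $\R^s$ of positive Lebesgue measure is not pluripolar in $\C^s$. In particular, it is a set of uniqueness for meromorphic functions.

We argue by induction on $d$, the case $d=1$ being trivial. Write $x=(a,b)\in\R^{d-1}\times\R$. By hypothesis and induction, almost all slices $f(\cdot,b)$ and $f(a,\cdot)$ agree almost everywhere with meromorphic functions $g_b$ on $\C^{d-1}$ and $h_a$ on $\C$.

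\smallskip\noindent\emph{Local extension.}
Take a rational point $(a_0,b_0)$, a rational $r>0$ and an integer $M$. Let $I$ be the set of $a$ with $|a-a_0|_\infty<r$ for which $h_a$ is holomorphic and bounded by $M$ on the disc of radius $2r$ about $b_0$. Define $J\subset(b_0-r,b_0+r)$ in the same way, using $g_b$ and the polydisc about $a_0$. These sets are measurable, because by Montel's theorem each condition is closed under convergence in measure of the slices. For almost every $(a,b)$, the function $g_b$ is holomorphic near $a$ and $h_a$ is holomorphic near $b$. So the countably many products $I\times J$ cover almost all of $\R^d$, and one of them has positive measure.

Move density points of $I$ and $J$ to the origin, dilate, and intersect with the unit cubes. We may then assume that $I$ and $J$ occupy at least half of $[-1,1]^{d-1}$ and $[-1,1]$. We may also assume that $h_a$ for $a\in I$, and $g_b$ for $b\in J$, are holomorphic and bounded by $M$ on polydiscs of radius $R>2+C_d$ about the origin. Their Taylor polynomials of degree $N$ approximate them within $MR^{-N}$ on the unit polydiscs.

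Let $P_N$ be the orthogonal projection of $f$, in $L^2(I\times J)$, onto the polynomials of degree at most $N$ in $a$ and at most $N$ in $b$. This projection is the product of the two partial projections, so
\[
 \|f-P_N\|_{L^2(I\times J)}\le CR^{-N}.
\]
By (P), $|P_{N+1}-P_N|\le C'(C_d/R)^N$ on the unit polydisc $\mathbb D^d$. Hence $P_N$ converges to a holomorphic function $F$ on $\mathbb D^d$, and $F=f$ almost everywhere on $I\times J$.

\smallskip\noindent\emph{Global extension.}
By uniqueness, $F(a,\cdot)=h_a$ for almost every $a\in I$, and $F(\cdot,b)=g_b$ for almost every $b\in J$. Applying (R) in each group of variables, we extend $F$ meromorphically to
\[
 (\mathbb D^{d-1}\times\C)\cup(\C^{d-1}\times\mathbb D).
\]
This is a complete Reinhardt domain whose logarithmically convex hull is $\C^d$. By (E), $F$ is meromorphic on $\C^d$. It agrees with $f$ almost everywhere on $I\times\R$. For almost every $b\in\R$, the meromorphic functions $F(\cdot,b)$ and $g_b$ therefore agree on a set of positive measure, and so coincide. Thus $F=f$ almost everywhere on $\R^d$. \qed

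\end{document}
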